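\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\oU}{\mathrm U}
\newcommand{\oO}{\mathrm O}
\newcommand{\oH}{\mathrm H}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Tor}{\operatorname{Tor}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\bG}{\mathbf G}
\newcommand{\bK}{\mathbf K}
\newcommand{\bP}{\mathbf P}
\newcommand{\CP}{\mathcal P}
\newcommand{\CM}{\mathcal M}
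\newcommand{\CO}{\mathcal O}
\newcommand{\CW}{\mathcal W}
\newcommand{\CX}{\mathcal X}
\newcommand{\Ha}{\oH^{\mathrm{alg}}}
\newcommand{\Hs}{\oH^{\infty}}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prp}[lem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Homological uniqueness of Bessel models]{Homological uniqueness of Bessel models and automatic continuity: the archimedean case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For archimedean general linear, unitary and orthogonal groups, we prove that the Bessel homology of a pair of standard modules vanishes in positive degrees and has dimension at most one in degree zero. In corank one, we prove for all Casselman--Wallach representations that this homology is computed by the underlying Harish-Chandra modules. In particular, the multiplicity one theorem holds for Harish-Chandra modules, with no continuity hypothesis.
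\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be one of the groups
\[
\GL_n(\R),\quad \GL_n(\C),\quad \oU(p,q),\quad \oO(p,q),\quad \oO_n(\C),
\]
and let $S_r=N_{S_r}\rtimes G_0$ be a Bessel subgroup of $G$, with $r\ge 0$. Fix a generic character $\chi$ of $S_r$ which is unitary on $N_{S_r}$. Jiang, Sun and Zhu \cite{JSZ} proved that
\begin{equation}\label{jsz}
\dim\Hom_{S_r}(\pi\hot\pi_0,\chi)\le 1
\end{equation}
for all irreducible Casselman--Wallach representations $\pi$ of $G$ and $\pi_0$ of $G_0$. They reduced this to the case $r=0$, which is due to Sun and Zhu \cite{SZ} and, for general linear groups, also to Aizenbud and Gourevitch \cite{AG}.

The space in \eqref{jsz} is the continuous dual of the degree zero term of the Schwartz homology $\oH_*(S_r;\pi\hot\pi_0\otimes\chi^{-1})$. Our first result concerns all degrees.

\begin{introtheorem}\label{A}
For all Casselman--Wallach representations $\pi$ of $G$ and $\pi_0$ of $G_0$, the spaces $\oH_i(S_r;\pi\hot\pi_0\otimes\chi^{-1})$ are finite dimensional. If $\pi$ and $\pi_0$ are standard modules, then
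\[
\oH_i(S_r;\pi\hot\pi_0\otimes\chi^{-1})=0\quad(i>0),\qquad
\dim\oH_0(S_r;\pi\hot\pi_0\otimes\chi^{-1})\le1 .
\]
The last dimension equals one when $G$ is $\GL_n(\R)$, $\GL_n(\C)$ or $\oO_n(\C)$.
\end{introtheorem}

Standard modules are defined in Section \ref{std}. Every irreducible representation is a quotient of one, so Theorem \ref{A} contains \eqref{jsz}. Every irreducible tempered representation, and more generally every standard module of the Langlands classification, is a direct summand of one. Theorem \ref{A} therefore proves the archimedean form of Prasad's Ext-vanishing conjecture \cite{Pr1,Pr2} for Bessel models.

Our second result removes the topology when $r=0$. Let $K$ be a maximal compact subgroup of $G$ such that $K_0=K\cap G_0$ is maximal compact in $G_0$.

\begin{introtheorem}\label{B}
Let $r=0$. Let $\pi$ and $\pi_0$ be Casselman--Wallach representations of $G$ and $G_0$, with Harish-Chandra modules $V$ and $V_0$. Then the natural map
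\[
\oH_i(\mathfrak g_0,K_0;V\otimes V_0)\longrightarrow\oH_i(G_0;\pi\hot\pi_0)
\]
is an isomorphism for every $i$. Every $(\mathfrak g_0,K_0)$-invariant linear functional on $V\otimes V_0$ extends continuously to $\pi\hot\pi_0$. In particular, if $V$ and $V_0$ are irreducible, then
\[
\dim\Hom_{\mathfrak g_0,K_0}(V\otimes V_0,\C)\le1 .
\]
\end{introtheorem}

Neither restriction can simply be dropped. The trivial representations of $\GL_2(\R)$ and $\GL_1(\R)$ have nonzero $\oH_1$, so the vanishing fails for general irreducible representations. For $G=\GL_3(\R)$ and $r=1$, the Harish-Chandra module of a principal series has six independent Whittaker functionals \cite{Ko}, so Theorem \ref{B} fails for $r>0$.

Over $p$-adic fields, Ext-vanishing is due to Chan and Savin \cite{ChS} and Chan \cite{Cha} for general linear groups. For orthogonal and unitary groups it is due to R.~Chen \cite{RC} in the tempered case, from which Prasad \cite{Pr2} deduced the case of standard modules. In the archimedean case, the closest result is that of Wu and Zhang \cite{WZ}. For $(\GL_{n+1},\GL_n)$ they proved finite dimensionality, and vanishing for irreducible generic representations. In degree zero, the multiplicities of standard modules were reduced to tempered ones by Xue \cite{Xue} and C.~Chen \cite{CC}, and finiteness of the coinvariants for real spherical subgroups goes back to \cite{AGKL}. To our knowledge, the higher vanishing is new for unitary and orthogonal groups, already for discrete series, and also for reducible standard modules of general linear groups.

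Theorem \ref{B} answers, for the pairs $(G\times G_0,G_0)$, the automatic continuity and comparison questions for reductive spherical subgroups; see \cite{AGKL} and W.-W.~Li \cite{Li}. Automatic continuity was known for symmetric subgroups \cite{BD}, and for spherical principal series of rank one orthogonal and unitary groups \cite{FO}. Li proved the comparison for admissible restrictions and for $\mathrm{SL}_2$. We do not settle these questions for arbitrary spherical subgroups.

The proof of Theorem \ref{A} first reduces to discrete series by Mackey theory. This step is a homological version of the method of \cite{JSZ,GGP,MW,Xue,CC}. It uses Casselman's comparison theorem for nilradical homology, recently proved in the preprint \cite{XY} of Xiao and Yu. Discrete series are then treated by shifting degrees. This idea is also used in \cite{RC}; here the shift comes from Johnson's resolution of a finite dimensional representation. We invoke \eqref{jsz} only for pairs of discrete series. For Theorem \ref{B}, we show that the algebraic coinvariants of a universal family form a torsion free module, and that continuous functionals account for its whole rank. The automatic continuity statement is proved independently of Theorem \ref{A} and of \cite{XY}.

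The paper is organized as follows. Section \ref{pre} contains the set-up and a vanishing lemma. In Section \ref{strA} we prove Theorem \ref{A}, assuming Proposition \ref{mackey}, whose proof occupies Section \ref{pmackey}. In Section \ref{strB} we prove Theorem \ref{B}, assuming Propositions \ref{alg} and \ref{an}. These are proved in Section \ref{last}.

\section{Bessel subgroups, standard modules and homology}\label{pre}

\subsection{Bessel subgroups}

As in \cite{JSZ}, let $\K$ be $\R\times\R$ or $\C\times\C$ with the involution exchanging the factors, or $\C$ with complex conjugation, or $\R$ or $\C$ with the trivial involution. Write $\K=\F\times\F$ (the \emph{linear case}) or $\K=\F$ (the \emph{field case}). The letter $\eps$ denotes a primitive idempotent of $\K$, so $\eps=1$ in the field case. Our groups are the isometry groups $\oU(E)$ of free nondegenerate hermitian $\K$-modules $E$.

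Suppose that there is an orthogonal decomposition
\begin{equation}\label{dec}
E=(X_r\oplus Y_r)\oplus E'\oplus\K v,
\end{equation}
with $X_r$ and $Y_r$ free isotropic of rank $r$. Take a complete flag $0=X_0\subset\dots\subset X_r$ of free submodules, and put $X_{r+1}=X_r\oplus\K v$. Then
\[
S_r=\{g\in\oU(E)\mid (g-1)X_{i+1}\subset X_i,\ 0\le i\le r\}=N_{S_r}\rtimes\oU(E').
\]
A character of $S_r$ is generic if it is nontrivial on every nonzero submodule of each quotient $\Hom_\K(X_{i+1}/X_i,X_i/X_{i-1})$ of $N_{S_r}$, $1\le i\le r$. After twisting $\pi_0$, which preserves standard modules, we may assume that $\chi$ is trivial on $\oU(E')$. All such $\chi$ are conjugate under a torus of $\GL(X_r)$.

For representations $\pi$ of $\oU(E)$ and $\pi'$ of $\oU(E')$, we write
\[
B_*(\pi,\pi')=B_*(\pi',\pi):=\oH_*(S_r;\pi\hot\pi'\otimes\chi^{-1}).
\]
Call a pair of hermitian modules \emph{relevant} if \eqref{dec} holds for it in one of the two orders. By Witt's theorem, relevance is preserved when a hyperbolic plane is added to or removed from either module. All pairs below are relevant. The \emph{rank} of a representation of $\oU(E)$ means the rank of $E$.

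\subsection{Schwartz homology}

Representations are smooth, of moderate growth, and realized on nuclear Fr\'echet spaces. We use the following facts from \cite[\S\S6--8]{CS}.

For an almost linear Nash group $Q$ with maximal compact subgroup $K_Q$, the homology $\oH_*(Q;Y)$ is computed by the Koszul complex of $(\mathfrak q,K_Q)$. Hence there are long exact sequences, and finite dimensional homology spaces are Hausdorff. Unnormalized Schwartz induction, denoted $\ind$, is exact and transitive. Let $\Delta_Q=|\det\mathrm{Ad}|$. For $Q$ in a unimodular group $H$, put $\Ind_Q^HY=\ind_Q^H(Y\otimes\Delta_Q^{1/2})$. Shapiro's lemma reads
\begin{equation}\label{shapiro}
\oH_*(H;\Ind_Q^HY\hot\pi)\cong\oH_*(Q;Y\hot\pi\otimes\Delta_Q^{-1/2}).
\end{equation}

A filtration $Y=Y_0\supset Y_1\supset\cdots$ by closed subrepresentations is \emph{complete} if $Y=\varprojlim Y/Y_j$. Schwartz induction and $\hot$ preserve such filtrations. If the graded pieces have zero homology, so does $Y$. We say that $Y$ is \emph{built from} a class of representations if it is obtained from them by repeatedly forming complete filtrations, finite ones included.

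Finally, consider the Schwartz sections of an equivariant tempered bundle $\mathcal E$, modulo those on the complement of a closed invariant Nash submanifold. By Borel's lemma, this quotient has a complete filtration whose graded pieces are the Schwartz sections of $\mathcal E\otimes\mathrm{Sym}^j(\text{conormal bundle})$ on the submanifold.

\subsection{Standard modules}\label{std}

Let $X\subset E$ be free isotropic of rank $k$. Its stabilizer $P_X$ has Levi quotient $\GL(X)\times\oU(X^\perp/X)$, where $\GL(X)=\prod_\eps\GL(\eps X)$. We write $\sigma\rtimes\pi$ for the representation induced from $\sigma\boxtimes\pi$, and $\times$ for parabolic induction in general linear groups. In the linear case,
\[
(\sigma_1\boxtimes\sigma_2)\rtimes\pi=\sigma_1\times\pi\times\sigma_2^\vee.
\]

The letter $\delta$ denotes an irreducible essentially square integrable representation of some $\GL_k(\F)$. Thus $k=1$, or $k=2$ and $\F=\R$. Define $e(\delta)\in\R$ by requiring that its central character have absolute value $t^{ke(\delta)}$ at $t>0$. A \emph{standard module} is a representation
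\begin{align*}
&\delta_1\times\dots\times\delta_m,&& e(\delta_1)\ge\dots\ge e(\delta_m)&&\text{(linear case)},\\
&\delta_1\rtimes\dots\rtimes\delta_m\rtimes\pi_d,&& e(\delta_1)\ge\dots\ge e(\delta_m)\ge0&&\text{(field case)}.
\end{align*}
Here $\pi_d$ is irreducible and square integrable. We call it the \emph{core}. A representation of the same form, with the $\delta_j$ in any order, has \emph{size at most $a$} if $a\ge0$ and all $|e(\delta_j)|\le a$.

Let $G^0$ be the identity component of $G=\oU(E)$. Call a representation of $G^0$ \emph{positive} if it is parabolically induced from an irreducible essentially square integrable representation whose exponent lies in the closed positive chamber. Its induction to $G$ is a finite direct sum of standard modules. (For split even orthogonal groups, conjugation by a reflection makes the last exponent nonnegative.) The Langlands standard modules of $G^0$ are direct summands of positive representations.

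\begin{lem}\label{devissage}
Consider a class of Casselman--Wallach representations of $G$ which contains the standard modules, is closed under direct summands, and contains the third term of a short exact sequence whenever it contains two. Then it contains all Casselman--Wallach representations.
\end{lem}

\begin{proof}
The representations of $G^0$ whose inductions lie in the class have the same closure properties, and include the Langlands standard modules. In such a module, the constituents other than the Langlands quotient have the same infinitesimal character and a strictly smaller Langlands exponent \cite[Ch.~IV]{BW}. By induction, all representations of $G^0$ of finite length are included. Every $\pi$ is a summand of $\Ind_{G^0}^G(\pi|_{G^0})$.
\end{proof}

\subsection{A vanishing lemma}

Let $H=\oU(E')$, and let $Z\subset\eps E'$ be an isotropic $\F$-subspace of dimension $l\ge1$. Its stabilizer $Q_Z$ is a parabolic subgroup of $H$, with nilradical $\fu$. Let $A_Z$ be the normal subgroup of $Q_Z$ of elements acting on $Z$ by a scalar $t>0$ and trivially on $Z^\perp/Z$. It is generated by the unipotent radical and a central one-parameter subgroup $z(t)$ of a Levi factor.

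Let $\pi'$ be a Casselman--Wallach representation of $H$, with Harish-Chandra module $V'$. The \emph{exponents of $\pi'$ along $Z$} are the eigenvalues of the generator of $z(t)$ on $\bigoplus_j\oH_j(\fu,V')\otimes\Delta_{Q_Z}^{-1/2}$. Let $\Gamma(\pi')\subset\C$ be the $\Q$-span of $1$ and of the standard coordinates of the infinitesimal characters occurring in $\pi'$.

\begin{lem}\label{exp}
The exponents of $\pi'$ along $Z$ lie in $\Gamma(\pi')$. If $\pi'$ has size at most $a$, their real parts are at least $-la$.
\end{lem}

\begin{proof}
The first assertion is the Casselman--Osborne lemma \cite{CO}.

The $\fu$-homology of $V'$ equals that of its $\fu$-adic completion (\cite[\S2]{HS}, \cite[\S2.1]{XY}), and $z(t)$ has positive weights on $\fu$. So it suffices to prove the second assertion for $j=0$. The exponents in degree zero are restrictions of degree zero exponents for a minimal parabolic subgroup. The leading ones among the latter are the leading asymptotic exponents of the matrix coefficients of $V'$ \cite[\S6]{HS}.

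These matrix coefficients are bounded by multiples of a spherical function $\varphi_\nu$, where all coordinates of $\nu$ lie in $[-a,a]$. On the split torus, $\varphi_\nu(x)\le\Xi(x)\max_wx^{w\nu}$, where $\Xi$ is Harish-Chandra's function and $w$ runs over the Weyl group \cite[Ch.~VII--VIII]{Kn}. Each $w\nu$ has absolute value at most $la$ on the generator of $z(t)$. This gives the bound.
\end{proof}

\begin{lem}\label{van}
Let $Y$ be a representation of $Q_Z$ on which $A_Z$ acts by $t^b$. If $-b$ is not an exponent of $\pi'$ along $Z$, then $\oH_*(H;\Ind_{Q_Z}^HY\hot\pi')=0$.
\end{lem}

\begin{proof}
We apply the comparison theorem \cite[Theorem 1.1]{XY} to the identity component of $H$. It says that the Koszul complex of $\fu$ with coefficients in $\pi'$ has differentials with closed range, and that $\oH_j(\fu,\pi')$ is the Casselman--Wallach globalization of $\oH_j(\fu,V')$. By nuclearity,
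\[
\oH_j(\fu,Y\hot\pi'\otimes\Delta_{Q_Z}^{-1/2})=Y\hot\oH_j(\fu,\pi')\otimes\Delta_{Q_Z}^{-1/2}.
\]
On this space the generator of $z(t)$ satisfies a polynomial equation with nonzero roots, so it is invertible. It is central in the Levi factor, so it acts as zero on the homology of the Levi factor with these coefficients. That homology therefore vanishes. Now use the Hochschild--Serre spectral sequence and \eqref{shapiro}.
\end{proof}

\section{The strategy, and proof of Theorem \ref{A}}\label{strA}

\subsection{Removing inducing data}

A principal series $|\cdot|^{s_1}\times\dots\times|\cdot|^{s_k}$ of $\GL_k(\F)$ is \emph{free from} given representations if the $s_j$ are purely imaginary and linearly independent over $\Q$ modulo the sum of the corresponding spaces $\Gamma$. For $\GL_k(\K)$ in the linear case, we impose this on all $2k$ parameters together.

Auxiliary principal series will always be chosen free from everything introduced before them. Each of them is then also free from those chosen later. If $\eta$ is free from $\sigma$, and $\sigma$ is essentially square integrable or a unitary principal series, then $\eta\times\sigma$ is irreducible \cite{SV}. Hence
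\begin{equation}\label{comm}
\eta\times\sigma\cong\sigma\times\eta.
\end{equation}

Let $\pi'$ be a Casselman--Wallach representation. A representation $\sigma=\boxtimes_\eps\sigma_\eps$ of $\GL_k(\K)$ is \emph{removable against $\pi'$} if each $\sigma_\eps$ satisfies one of the following conditions:
\begin{enumerate}
\item[(a)] $\sigma_\eps$ is a principal series free from $\pi'$;
\item[(b)] $\sigma_\eps$ is essentially square integrable, and $\pi'$ has size at most $e(\sigma_\eps)$.
\end{enumerate}
The next proposition is proved in Section \ref{pmackey}.

\begin{prp}\label{mackey}
Let $\pi_1$ and $\pi'$ be Casselman--Wallach representations, and let $\sigma$ be removable against $\pi'$. If the rank of $\sigma\rtimes\pi_1$ exceeds that of $\pi'$ by one, then $B_*(\sigma\rtimes\pi_1,\pi')\cong B_*(\pi_1,\pi')$.
\end{prp}

\begin{lem}\label{free}
If $\eta$ is a principal series of $\GL_k(\K)$ free from $\pi$ and $\pi'$, then $B_*(\eta\rtimes\pi,\pi')\cong B_*(\pi,\pi')$.
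\end{lem}

\begin{proof}
By induction in stages we may take $k=1$. Let $n$ and $m$ be the ranks of $\pi$ and $\pi'$.

If $n<m$, choose an auxiliary $\eta'$, possibly of rank zero, such that $\eta'\rtimes\eta\rtimes\pi$ has rank $m+1$. Proposition \ref{mackey}, applied with $\sigma=\eta'\times\eta$ and with $\sigma=\eta'$, identifies both sides with $B_*(\eta'\rtimes\eta\rtimes\pi,\pi')$.

If $n>m$, choose $\eta'$ such that $\eta'\rtimes\pi'$ has rank $n+1$. Repeated use of the first case gives
\[
B_*(\pi,\pi')\cong B_*(\pi,\eta'\rtimes\pi')\cong B_*(\eta\rtimes\pi,\eta'\rtimes\pi')\cong B_*(\eta\rtimes\pi,\pi').\qedhere
\]
\end{proof}

\begin{prp}\label{remove}
Proposition \ref{mackey} holds without the condition on the ranks.
\end{prp}

\begin{proof}
If the rank of $\sigma\rtimes\pi_1$ is too large, replace $\pi'$ by $\eta\rtimes\pi'$ for a suitable auxiliary $\eta$. Since $\eta$ is unitary, $\sigma$ remains removable. If the rank is too small, replace $\sigma\rtimes\pi_1$ by $\eta\rtimes\sigma\rtimes\pi_1$, which is $\sigma\rtimes\eta\rtimes\pi_1$ by \eqref{comm}. By Lemma \ref{free}, these replacements change neither side.
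\end{proof}

By Lemma \ref{devissage}, applied in each variable, the finite dimensionality in Theorem \ref{A} follows from the assertion about standard modules. So let $\pi$ and $\pi'$ be standard.

\subsection{The linear case}

Among the factors of $\pi$ and $\pi'$, take a factor $\delta$ with $|e(\delta)|$ maximal, say in $\pi$. We may take it to be the first factor if $e(\delta)\ge0$, and the last one otherwise. The two cases are exchanged by interchanging the idempotents, so suppose $\pi=\delta\times\pi_1$ with $e(\delta)\ge0$.

Let $\eta_1\boxtimes\eta_2$ be auxiliary, with both factors on the same group $\GL_k(\F)$ as $\delta$. Lemma \ref{free}, \eqref{comm} and Proposition \ref{remove} give
\[
B_*(\pi,\pi')\cong B_*\bigl((\delta\boxtimes\eta_2)\rtimes(\eta_1\times\pi_1),\pi'\bigr)\cong B_*(\eta_1\times\pi_1,\pi').
\]
Thus $\delta$ has been replaced by auxiliary characters. These are unitary and commute with the remaining factors by \eqref{comm}, so we can repeat the step until all the original factors are gone. Lemma \ref{free} then removes the auxiliary characters two at a time, until the ranks are $1$ and $0$. The Bessel subgroup is now trivial. Hence $B_*(\pi,\pi')$ is $\C$, placed in degree zero.

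\subsection{The field case}

Among the factors $\delta_j$ of $\pi$ and $\pi'$, the largest exponent is attained by the first factor of one of the two modules. Proposition \ref{remove} removes that factor. Repeating this, we obtain
\begin{equation}\label{cores}
B_*(\pi,\pi')\cong B_*(\pi_d,\pi'_d),
\end{equation}
where $\pi_d$ and $\pi_d'$ are the cores.

It suffices to prove that this homology vanishes in positive degrees and is finite dimensional in degree zero. Indeed, $B_0$ is then Hausdorff, and \eqref{jsz} for the cores bounds its dimension by one. For complex orthogonal groups the cores have ranks $1$ and $0$, so the dimension is exactly one.

We use induction on the sum of the ranks of the cores. Suppose that $\pi_d$ has the larger rank, and let $G$ be its group. If $G$ is compact, the claim is clear. Otherwise $G$ is a unitary or real orthogonal group with a compact Cartan subgroup. Put $q_G=\frac12\dim G/K$.

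Johnson's resolution \cite{Jo} gives, for each discrete series representation of $G^0$, an exact sequence
\[
0\to C_{q_G}\to\dots\to C_1\to C_0\to\Phi\to0
\]
with the following properties. The representation $\Phi$ is finite dimensional and irreducible. The given discrete series is a direct summand of $C_{q_G}$. For $j<q_G$, the term $C_j$ is a finite direct sum of positive representations induced from proper parabolic subgroups. (The sequence is dual to the Cousin complex of a dominant line bundle for the $K^0_\C$-orbits on the flag variety. The closed orbits have codimension $q_G$, and the terms are identified in \cite{HMSW}.)

Globalize the sequence and induce it to $G$, keeping the notation. We can arrange that $\pi_d$ is a summand of $C_{q_G}$. For $j<q_G$, the term $C_j$ is now a sum of standard modules with cores of smaller rank.

Choose an auxiliary $\eta$, possibly of rank zero, such that $W=\eta\rtimes\pi_d'$ has rank one less than $\pi_d$. Let $H\subset G$ be its group. Then $W$ is standard, and by Lemma \ref{free},
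\[
B_*(\pi_d,\pi_d')\cong\oH_*(H;\pi_d\hot W).
\]
For $j<q_G$, the induction hypothesis says that $\oH_*(H;C_j\hot W)$ is finite dimensional and concentrated in degree zero. The Koszul complex of $\Phi\otimes W$ is finite dimensional, since $W$ is admissible. The long exact sequences now show that $\oH_*(H;C_{q_G}\hot W)$ is finite dimensional, and that
\begin{equation}\label{shift}
\oH_i(H;C_{q_G}\hot W)\cong\oH_{i+q_G}(H;\Phi\otimes W)\qquad(i>0).
\end{equation}

If $\eta$ has positive rank, the infinitesimal character of $W$ has a nonreal coordinate. The right side of \eqref{shift} then vanishes by Wigner's lemma. Otherwise $W$ is a discrete series representation, and its homology with finite dimensional coefficients is concentrated in degree $q_H$ \cite[II.5]{BW}. Since $q_H\le q_G$, the right side vanishes again. This proves Theorem \ref{A}. \qed

\section{Proof of Proposition \ref{mackey}}\label{pmackey}

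\subsection{Restriction to the mirabolic subgroup}

Let $T$ be an $\F$-space of dimension $k$, with a hyperplane $T'$. Let $M=\GL(T')\ltimes T'$ be the group of automorphisms preserving $T'$ and acting trivially on $T/T'$. Put $\CW=\ind_N^M\psi$, where $N\subset M$ is a maximal unipotent subgroup and $\psi$ is a generic unitary character.

For a nonzero subspace $Z\subset T'$, let $M_Z$ be its stabilizer in $M$. A representation $\ind_{M_Z}^MY$ is \emph{elementary of type $(Z,b)$} if the elements acting on $Z$ by a scalar $t>0$ and trivially on $T/Z$ act on $Y$ by $t^b$.

\begin{lem}\label{mirabolic}
In each of the following cases, $\sigma|_M$ has a closed subrepresentation isomorphic to $\CW$, and the quotient is built from elementary representations of the stated types.
\begin{enumerate}
\item[(a)] $\sigma=|\cdot|^{s_1}\times\dots\times|\cdot|^{s_k}$. The types satisfy $b\in\sum_{j\in J}s_j+\Q$ for a nonempty set $J$.
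\item[(b)] $\sigma$ is essentially square integrable. The types satisfy $Z=T'$, $\dim Z=1$ and $\Re b>e(\sigma)$.
\end{enumerate}
\end{lem}

\begin{proof}
For $k=1$ we have $\sigma|_M=\CW=\C$. Let $k>1$.

(a) Write $\sigma=|\cdot|^{s_1}\times\sigma'$ as a space of sections over the projective space $\mathbb P(T)$. The group $M$ has two orbits. By Borel's lemma, the closed orbit $\mathbb P(T')$ contributes elementary pieces with $Z$ a line and $b\in s_1+\Q$.

The open orbit is $M/\GL(T')$. Up to a twist by a rational power of $|\det|$, it contributes the subrepresentation $\mathcal S(T')\hot\sigma'$, where $\mathcal S$ denotes Schwartz functions. Apply the Fourier transform, so that $T'\subset M$ acts by multiplication by characters on the dual space. The jets at the origin contribute elementary pieces with $Z=T'$ and $b\in s_2+\dots+s_k+\Q$.

The functions flat at the origin form the subrepresentation
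\[
\ind_{M'\ltimes T'}^M\bigl((\sigma'\otimes|\det|^c)|_{M'}\otimes\psi\bigr),\qquad c\in\Q.
\]
Here $\psi|_{T'}$ is given by a nonzero linear form on $T'$, and its stabilizer $M'$ is the mirabolic subgroup for the kernel $T''$ of this form. The functor $\ind_{M'\ltimes T'}^M(\,\cdot\otimes\psi)$ takes the representation $\CW$ of $M'$ to that of $M$. It preserves elementary representations of type $(Z,b)$ with $Z\subset T''$, because $\psi$ is trivial on $Z$. Induction on $k$ completes the proof.

(b) Here $\F=\R$ and $k=2$. The Kirillov model of $\sigma$ consists of the functions $|x|^c\varphi(x)$ on $\R^\times$, where $\varphi$ is a Schwartz function on each closed half-line. Moreover $\Re c=e(\sigma)+\kappa/2$, with $\kappa\ge2$ the lowest weight. (The weight vectors are Laguerre functions.) The subspace $\mathcal S(\R^\times)$ is $\CW$. Taylor expansion at $0^\pm$ gives a complete filtration of the quotient, with pieces of type $(T',c+j)$, $j\ge0$.
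\end{proof}

\subsection{The boundary}

We return to Proposition \ref{mackey}. Let $\sigma\rtimes\pi_1$ and $\pi'$ be representations of $G=\oU(E)$ and $H=\oU(E')$, where $E=E'\oplus\K e$. Then $\sigma\rtimes\pi_1$ is a space of sections over the manifold $\CX$ of free isotropic submodules $X\subset E$ of rank $k$. Put
\[
\CX_\eps=\{X\in\CX\mid\eps X\subset E'\},\qquad\CX^\circ=\CX\setminus\bigcup_\eps\CX_\eps.
\]
Each $\CX_\eps$ is a closed $H$-stable submanifold, possibly empty. Its conormal space at $X$ is $\eps X$, regarded as a real vector space.

We apply Borel's lemma along $\CX_\eps$. In the linear case we do so first for one idempotent, and then for the other on the complement. The map $X\mapsto Z=\eps X$ fibres each stratum over $H/Q_Z$. So each graded piece has the form $\Ind_{Q_Z}^HY$, where $Y$ is a space of Schwartz sections over a fibre.

The group $A_Z$ acts trivially on $Z^\perp/Z$, where the orthogonal is now taken in $E$. It therefore fixes each point $X$ of the fibre, and acts trivially on $X/Z$ and $X^\perp/X$. On $A_Z$ we have $\Delta_{P_X}/\Delta_{Q_Z}=t^{k[\F:\R]}$. If $t^s$ is the central character of $\sigma_\eps$ on positive scalars, it follows that $A_Z$ acts on $Y$ by $t^b$, with
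\[
b=s+\tfrac12k[\F:\R]+j,\qquad j\ge0.
\]
If $\sigma_\eps$ satisfies (a), then $b\notin\Gamma(\pi')$. If it satisfies (b), then $\Re b>ke(\sigma_\eps)$. By Lemmas \ref{exp} and \ref{van}, these pieces contribute no homology. Only the Schwartz sections over $\CX^\circ$ remain.

\subsection{The open orbit}

For $X\in\CX^\circ$, the module $X'=X\cap E'$ is free of rank $k-1$, and $X=X'\oplus\K(e+v)$. Here $v\in E'$ is orthogonal to $X'$, is unique modulo $X'$, and satisfies $\la v,v\ra=-\la e,e\ra$. By Witt's theorem, $H$ is transitive on $\CX^\circ$.

The stabilizer $H_X$ maps onto $\prod_\eps M_\eps\times\oU(X^\perp/X)$, where $M_\eps$ is the mirabolic subgroup of $\eps X\supset\eps X'$. Since the orbit is open, $\Delta_{P_X}$ and $\Delta_{H_X}$ agree on $H_X$. The Schwartz sections over $\CX^\circ$ therefore form the representation
\[
\Ind_{H_X}^H\bigl((\boxtimes_\eps\,\sigma_\eps|_{M_\eps})\boxtimes\pi_1\bigr).
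\]

Apply Lemma \ref{mirabolic} to one factor $\sigma_\eps$ at a time, and consider an elementary piece of type $(Z,b)$. The group $A_Z$ is normal in $Q_Z$ and is contained in $H_X$. It acts trivially on $X/Z$ and on $X^\perp/X$. By induction in stages, the piece contributes $\Ind_{Q_Z}^HY$, where $A_Z$ acts on $Y$ by $t^{b+c}$ for some $c\in\Q$.

In case (a) we have $b+c\notin\Gamma(\pi')$. In case (b) we have $Z=\eps X'$, so $H_X\subset Q_Z$. As $A_Z$ acts trivially on $Q_Z/H_X$, the two modular characters agree on $A_Z$. Thus $c=0$ and $\Re(b+c)>e(\sigma_\eps)$. In both cases Lemmas \ref{exp} and \ref{van} show that the piece contributes no homology.

We may therefore replace every $\sigma_\eps$ by $\CW$. The inverse image in $H_X$ of $\prod_\eps N_\eps\times\oU(X^\perp/X)$ is the Bessel subgroup $S_{k-1}$ of $H$ attached to a complete flag in $X'$ and the vector $v$. The characters $\psi$ pull back to a generic character of $S_{k-1}$, again denoted $\psi$. By \eqref{shapiro},
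\[
B_*(\sigma\rtimes\pi_1,\pi')\cong\oH_*\bigl(H;\ind_{S_{k-1}}^H(\psi\otimes\pi_1)\hot\pi'\bigr)\cong B_*(\pi_1,\pi').
\]
This proves Proposition \ref{mackey}. \qed

\section{The strategy, and proof of Theorem \ref{B}}\label{strB}

\subsection{A universal family}

Write $E=E'\oplus\K e$, and scale the form so that $\la e,e\ra=1$. Put $G=\oU(E)$ and $H=\oU(E')$. Let $K$ and $K_H=K\cap H$ be maximal compact subgroups, and put
\[
\bG=G\times H,\qquad\bK=K\times K_H.
\]
We embed $H$ diagonally in $\bG$. For a Harish-Chandra module $V$ of $\bG$ with globalization $V^\infty$, consider the natural map
\[
c_i:\Ha_i(V):=\oH_i(\mathfrak h,K_H;V)\longrightarrow\Hs_i(V):=\oH_i(H;V^\infty).
\]

Let $\bP=\mathbf{MAN}$ be a minimal parabolic subgroup of $\bG$, and let $\mathfrak a$ be the Lie algebra of $\mathbf A$. For $\lambda\in\mathfrak a_\C^*$, let $I(\lambda)$ be the spherical principal series, realized on $C^\infty(\bK/\mathbf M)$. Put
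\[
\CP=\mathcal U(\mathrm{Lie}\,\bG)\otimes_{\mathcal U(\mathrm{Lie}\,\bK)}\C,\qquad R=\CP^{\bK}=\operatorname{End}_{\mathrm{Lie}\,\bG,\bK}(\CP),
\]
where enveloping algebras are complexified. The Harish-Chandra isomorphism identifies $R$ with the invariants in $\C[\mathfrak a_\C^*]$ of the Weyl group $N_\bK(\mathbf A)/\mathbf M$. This is a polynomial algebra. By \cite{KR}, $\CP$ is the tensor product of $R$ with a $\bK$-module of finite multiplicities. Sending $1$ to the constant function defines a map $j_\lambda:\CP\to I(\lambda)$, under which $R$ acts by evaluation at $\lambda$.

Define a compact subgroup $L\subset H$ as follows. In the linear and complex orthogonal cases, $L$ is trivial. If $E$ has signature $(p,q)$, then $L=\oU(D)$, where $D\subset E'$ is positive definite of dimension $p-q-1$ if $p>q$, and negative definite of dimension $q-p$ if $p\le q$.

Let $\Phi$ be a finite dimensional algebraic representation of the real algebraic group $\bG$. Put
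\[
d=\dim\Phi^L,\qquad\CM=\oH_0(\mathfrak h,K_H;\CP\otimes\Phi).
\]
The following two propositions are proved in Section \ref{last}.

\begin{prp}\label{alg}
The $R$-module $\CM$ is finitely generated and torsion free, of rank at most $d$. Moreover, $\oH_i(\mathfrak h,K_H;\CP\otimes\Phi)=0$ for $i>0$.
\end{prp}

\begin{prp}\label{an}
There are $d$ meromorphic families $\mu_1(\lambda),\dots,\mu_d(\lambda)$, $\lambda\in\mathfrak a_\C^*$, of continuous $H$-invariant functionals on $I(\lambda)\otimes\Phi$, which are linearly independent away from their poles.
\end{prp}

For a maximal ideal $\fm\subset R$ and $k\ge1$, define the Harish-Chandra module
\[
\CP_k=(\CP/\fm^k\CP)\otimes\Phi.
\]
The Koszul complex of $\CP\otimes\Phi$ consists of free $R$-modules, and it resolves $\CM$ by Proposition \ref{alg}. Hence
\begin{equation}\label{tor}
\Ha_i(\CP_k)=\Tor_i^R(\CM,R/\fm^k).
\end{equation}

Every Harish-Chandra module $V$ is a quotient of a finite sum of modules $\CP_k$, for suitable $\Phi$, $\fm$ and $k$. Indeed, every $\bK$-type occurs in some $\Phi$, and
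\[
\Hom_{\mathrm{Lie}\,\bG,\bK}(\CP\otimes\Phi,V)=\Hom_\bK(\Phi,V)
\]
is a finite dimensional $R$-module. In particular, $\Ha_0(V)$ is finite dimensional.

\subsection{Automatic continuity}

Let $\mathcal N(V)\subset\Ha_0(V)$ be the common kernel of the continuous invariant functionals on $V^\infty$. We shall prove that $\mathcal N(V)=0$. Since $\Ha_0(V)$ is finite dimensional, this says precisely that every invariant functional on $V$ is continuous.

The sequence
\[
0\to\mathcal N(V)\to\Ha_0(V)\to\Hom_H(V^\infty,\C)^*\to0
\]
is exact, and its last two terms are right exact in $V$. By the snake lemma, $\mathcal N$ preserves surjections. It therefore suffices to treat $V=\CP_k$. Moreover, the transition maps of the system $\mathcal N(\CP_k)$ are onto, so it suffices to show that
\[
\varprojlim_k\mathcal N(\CP_k)\subset\widehat\CM:=\varprojlim_k\CM/\fm^k\CM
\]
is zero.

Choose $\lambda_0\in\mathfrak a_\C^*$ above $\fm$. Let $\CO$ be the ring of formal power series at $\lambda_0$, with maximal ideal $\mathfrak n$. The completion $\widehat R$ of $R$ at $\fm$ is a subring of $\CO$. Multiply the $\mu_u$ by a nonzero holomorphic function, so that they become holomorphic near $\lambda_0$. The functionals $\mu_u(\lambda)\circ(j_\lambda\otimes1)$ then define $R$-linear maps $\phi_u:\CM\to\CO$. Together they extend to an $\widehat R$-linear map
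\[
\phi:\widehat\CM\to\CO^d.
\]

We claim that $\phi$ is injective. For a dense set of $\lambda$, the representation $I(\lambda)$ is irreducible, so $j_\lambda$ has dense image. At some such $\lambda$ near $\lambda_0$, the $d$ functionals on $\CM$ are linearly independent. So there are $m_1,\dots,m_d\in\CM$ with $\det(\phi_u(m_v))\ne0$ in $\CO$. By Proposition \ref{alg}, $\CM$ embeds in $R^d$, so $\widehat\CM$ is torsion free of rank at most $d$ over $\widehat R$. Every $x\in\widehat\CM$ therefore satisfies a relation $ax=\sum a_vm_v$ with $a\ne0$. If $\phi(x)=0$, all the $a_v$ vanish, and so $x=0$.

Now let $I_k$ be the Casselman--Wallach representation on $C^\infty(\bK/\mathbf M)\otimes\CO/\mathfrak n^k$ given by the Taylor expansion of the family $I(\lambda)$. The maps $j_\lambda$ give a morphism $\CP/\fm^k\CP\to I_k$, which extends to the globalization. The Taylor expansion of $\mu_u$ is a continuous invariant map $I_k\otimes\Phi\to\CO/\mathfrak n^k$. Hence $\phi_u$ modulo $\mathfrak n^k$ is continuous on $\CP_k^\infty$, and so it kills $\mathcal N(\CP_k)$. Thus $\phi$ kills $\varprojlim\mathcal N(\CP_k)$, and this limit is zero.

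This proves automatic continuity. It also shows that $c_0$ is injective for all $V$.

\subsection{Higher degrees}

We show by induction on $i$ that $c_i$ is injective for all $V$. Let $i>0$. By \eqref{tor} and the Artin--Rees lemma, the map $\Ha_i(\CP_{k'})\to\Ha_i(\CP_k)$ is zero when $k'$ is large compared with $k$. So there is an exact sequence of Harish-Chandra modules
\[
0\to V''\to V'\to V\to0
\]
for which $\Ha_i(V')\to\Ha_i(V)$ is zero. The composite
\[
\Ha_i(V)\to\Ha_{i-1}(V'')\to\Hs_{i-1}(V'')
\]
is then injective, and it factors through $c_i$. This completes the induction.

Suppose now that $V^\infty=\pi\hot\pi_0$ with $\pi$ and $\pi_0$ standard. By Theorem \ref{A}, the target of $c_i$ is zero for $i>0$. The target of $c_0$ is finite dimensional and Hausdorff, and the image of $c_0$ is dense. So all the $c_i$ are isomorphisms. Lemma \ref{devissage} in each variable, together with the five lemma, gives the same conclusion for arbitrary $\pi$ and $\pi_0$. The last assertion of Theorem \ref{B} follows from automatic continuity and \eqref{jsz}. \qed

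\section{Proof of Propositions \ref{alg} and \ref{an}}\label{last}

\subsection{The open orbit on $\bG/\bP$}\label{frames}

Let $w$ and $w'$ be the maximal ranks of free isotropic submodules of $E$ and $E'$. Then $w-w'\in\{0,1\}$. Put $J=w+w'$. A \emph{frame} is a sequence $v_1,\dots,v_J$ of pairwise orthogonal vectors in $E'$ with $\la v_j,v_j\ra=(-1)^j$. By Witt's theorem and a count of signatures, the set of frames is $H/L$.

Put $v_0=y_0=e$. A frame determines maximal isotropic flags in $E$ and $E'$, with bases
\[
x_i=v_{2i-2}+v_{2i-1}\quad(1\le i\le w),\qquad y_i=v_{2i-1}+v_{2i}\quad(1\le i\le w').
\]
Take for $\bP$ the stabilizer of the pair of flags attached to a fixed frame.

For arbitrary bases $(x_i)$ and $(y_i)$ of maximal isotropic flags, define $D_1,\dots,D_J\in\K$ by
\[
D_{2i-1}=\det(\la x_a,y_{b-1}\ra)_{1\le a,b\le i},\qquad D_{2i}=\det(\la x_a,y_b\ra)_{1\le a,b\le i}.
\]
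A pair of flags comes from a frame if and only if all the $D_j$ are units, and the frame is then unique. To see this, note that if $D_1$ is a unit, there is a unique multiple of $x_1$ of the form $e+v_1$ with $v_1\in E'$. Now replace $(E,E',e)$ by $(E',E'\cap v_1^\perp,v_1)$. Keep the flag in $E'$, and intersect the other flag with $E'$. Up to units and the involution of $\K$, the new minors are $D_2,\dots,D_J$, and we continue by induction. Conversely, the matrices attached to a frame are triangular with unit diagonal entries.

The recursion also shows that the frame is a rational function of the bases, whose denominators are products of the $D_j$ and their conjugates. We have found an open orbit $H/L\subset\bG/\bP$. In particular,
\begin{equation}\label{dim}
\dim H-\dim L=\dim\bG/\bK-\dim\mathfrak a .
\end{equation}

\subsection{Proof of Proposition \ref{an}}

Apply $g=(g_1,g_2)\in\bG$ to the fixed bases, so that the $D_j$ become functions on $\bG$. List the functions $|\eps D_j|^2$ as $\xi_1,\xi_2,\dots$. In the linear case, add $|\det g_1/\det g_2|^2$ to the list, with determinants taken on a fixed component.

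These functions are nonnegative and real analytic. They are left $H$-invariant, right $\mathbf{MN}$-invariant, and eigenfunctions for $\mathbf A$ on the right. Their weights form a basis of $\mathfrak a^*$. Indeed, each $D_j$ involves exactly one new basis vector. In the linear case, the determinant quotient accounts for the middle coordinate of the module of odd rank.

The set $\Omega$ on which all $\xi_j\ne0$ is the inverse image of the open orbit. For $g\in\Omega$, let $h(g)\in H/L$ be its frame. For $u\in(\Phi^*)^L$, put
\[
\kappa_{\lambda,u}(g)=\prod_j\xi_j(g)^{s_j(\lambda)}\cdot h(g)u\quad(g\in\Omega),
\]
and extend this by zero. Here $\lambda\mapsto(s_j(\lambda))$ is the affine isomorphism for which $\kappa_{\lambda,u}f$ is a density on $\bG/\bP$ for all $f\in I(\lambda)$.

Since $\Phi$ is algebraic, $h(g)u$ is a polynomial in the entries of the frame. By Section \ref{frames}, it becomes real analytic on $\bG$ after multiplication by a power of $\prod\xi_j$. When all $\Re s_j$ are large, $\kappa_{\lambda,u}$ is therefore continuous, and
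\[
f\otimes\varphi\mapsto\int_\bK\la\kappa_{\lambda,u}(k),\varphi\ra f(k)\,dk
\]
is a continuous $H$-invariant functional on $I(\lambda)\otimes\Phi$.

Products of complex powers of nonnegative real analytic functions on a compact manifold continue meromorphically as distributions \cite{At}. So these functionals continue meromorphically to $\mathfrak a_\C^*$, and they remain invariant. On functions supported in the open orbit they are still given by the integral. Hence they are linearly independent as $u$ runs over a basis of $(\Phi^*)^L$. \qed

\subsection{Proof of Proposition \ref{alg}}

Let $\fp$ and $\fp'$ be the $(-1)$-eigenspaces of the Cartan involution for $G$ and $H$. Filter $\CP$ by degree. Then $\gr\CP$ is the complexified symmetric algebra $S(\fp\oplus\fp')$, and $\gr R=S(\fp\oplus\fp')^\bK$.

The Koszul complex of $\CP\otimes\Phi$ is filtered accordingly. Its associated graded complex is the $K_H$-invariant part of $\Phi$ tensored with the Koszul complex of the diagonal subspace $\fp'\subset S(\fp\oplus\fp')$. A basis of this subspace is a regular sequence. So the higher homology vanishes, and
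\[
\gr\CM=(\C[\fp]\otimes\Phi)^{K_H}.
\]
Here we use the trace form to identify the annihilator of the diagonal with the set of pairs $(X,-X')$, where $X\in\fp$ and $X'$ is its projection to $\fp'$. The algebra $\gr R$ acts through the restriction map
\begin{equation}\label{res}
\gr R\longrightarrow\mathcal A:=\C[\fp]^{K_H}.
\end{equation}

We first note that the stabilizer in $K_H$ of every $X\in\fp$ contains an $H$-conjugate of $L$. Only the case of signature $(p,q)$ needs an argument. Write $E=E_+\oplus E_-$ with $e\in E_+$, so that $X$ exchanges the two summands. If $p>q$, the orthogonal complement of $XE_-+\K e$ in $E_+$ has dimension at least $p-q-1$. If $p\le q$, the space $E_-\cap\ker X$ has dimension at least $q-p$. In either case the subspace lies in $E'$ and is killed by $X$, so its isometry group fixes $X$.

Next we show that \eqref{res} is an isomorphism. In all five cases, $\fp$ is a space of hermitian matrices
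\[
X=\begin{pmatrix}X'&b\\ b^*&c\end{pmatrix},
\]
and $K_H$ is a compact orthogonal or unitary group, or a product of two such groups. By the first fundamental theorem of invariant theory, $\mathcal A$ is generated by $c$, the $\operatorname{tr}X'^j$ and the $b^*X'^jb$. The identity
\[
\frac{\det(t-X)}{\det(t-X')}=t-c-\sum_{j\ge0}b^*X'^jb\;t^{-j-1}
\]
shows that all of these are polynomials in the coefficients of the characteristic polynomials of $X$ and $X'$. So \eqref{res} is onto.

The dimension of $\mathcal A$ is the codimension of a generic $K_H$-orbit in $\fp$. By the statement about stabilizers and \eqref{dim},
\[
\dim\mathcal A\ge\dim\fp-\dim K_H+\dim L=\dim\mathfrak a=\dim\gr R .
\]
Since $\gr R$ is a domain, \eqref{res} is also injective.

The module of covariants $\gr\CM$ is finitely generated and torsion free over $\mathcal A$. To bound its rank, take $\nu_0,\dots,\nu_d\in\gr\CM$ and a $K_H$-invariant inner product on $\Phi$. At every $X\in\fp$, the vectors $\nu_i(X)$ are fixed by a conjugate of $L$, so they lie in a space of dimension $d$. Their Gram matrix has entries in $\mathcal A$, and is therefore singular over $\mathcal A$. A nonzero null vector $(a_i)$ with entries in $\mathcal A$ gives a relation $\sum a_i\nu_i=0$. Thus $\gr\CM$ has rank at most $d$.

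Finite generation, torsion freeness and rank all pass from $\gr\CM$ to $\CM$. This proves Proposition \ref{alg}. \qed

\begin{thebibliography}{HMSW}

\bibitem[AG]{AG} A. Aizenbud and D. Gourevitch, \emph{Multiplicity one theorem for $(\GL_{n+1}(\R),\GL_n(\R))$}, Selecta Math. 15 (2009).

\bibitem[AGKL]{AGKL} A. Aizenbud, D. Gourevitch, B. Kr\"otz and G. Liu, \emph{Hausdorffness for Lie algebra homology of Schwartz spaces and applications to the comparison conjecture}, Math. Z. 283 (2016).

\bibitem[At]{At} M. Atiyah, \emph{Resolution of singularities and division of distributions}, Comm. Pure Appl. Math. 23 (1970).

\bibitem[BD]{BD} E. van den Ban and P. Delorme, \emph{Quelques propri\'et\'es des repr\'esentations sph\'eriques pour les espaces sym\'etriques r\'eductifs}, J. Funct. Anal. 80 (1988).

\bibitem[BW]{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

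\bibitem[CO]{CO} W. Casselman and M. S. Osborne, \emph{The $\mathfrak n$-cohomology of representations with an infinitesimal character}, Compositio Math. 31 (1975).

\bibitem[Cha]{Cha} K. Y. Chan, \emph{Ext-multiplicity theorem for standard representations of $(\GL_{n+1},\GL_n)$}, arXiv:2104.11528.

\bibitem[ChS]{ChS} K. Y. Chan and G. Savin, \emph{A vanishing Ext-branching theorem for $(\GL_{n+1}(F),\GL_n(F))$}, Duke Math. J. 170 (2021).

\bibitem[CC]{CC} C. Chen, \emph{Multiplicity formula for induced representations: Bessel and Fourier--Jacobi models over Archimedean local fields}, arXiv:2308.02912.

\bibitem[RC]{RC} R. Chen, \emph{Ext-analogues of Gan--Gross--Prasad models vanish for tempered representations}, arXiv:2303.12619.

\bibitem[CS]{CS} Y. Chen and B. Sun, \emph{Schwartz homologies of representations of almost linear Nash groups}, J. Funct. Anal. 280 (2021).

\bibitem[FO]{FO} J. Frahm and B. \O rsted, \emph{The compact picture of symmetry-breaking operators for rank-one orthogonal and unitary groups}, Pacific J. Math. 302 (2019).

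\bibitem[GGP]{GGP} W. T. Gan, B. Gross and D. Prasad, \emph{Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque 346 (2012).

\bibitem[HMSW]{HMSW} H. Hecht, D. Mili\v ci\'c, W. Schmid and J. Wolf, \emph{Localization and standard modules for real semisimple Lie groups I}, Invent. Math. 90 (1987).

\bibitem[HS]{HS} H. Hecht and W. Schmid, \emph{Characters, asymptotics and $\mathfrak n$-homology of Harish-Chandra modules}, Acta Math. 151 (1983).

\bibitem[JSZ]{JSZ} D. Jiang, B. Sun and C.-B. Zhu, \emph{Uniqueness of Bessel models: the archimedean case}, Geom. Funct. Anal. 20 (2010).

\bibitem[Jo]{Jo} J. F. Johnson, \emph{Lie algebra cohomology and the resolution of certain Harish-Chandra modules}, Math. Ann. 267 (1984).

\bibitem[Kn]{Kn} A. Knapp, \emph{Representation theory of semisimple groups}, Princeton Univ. Press, 1986.

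\bibitem[Ko]{Ko} B. Kostant, \emph{On Whittaker vectors and representation theory}, Invent. Math. 48 (1978).

\bibitem[KR]{KR} B. Kostant and S. Rallis, \emph{Orbits and representations associated with symmetric spaces}, Amer. J. Math. 93 (1971).

\bibitem[Li]{Li} W.-W. Li, \emph{Higher localization and higher branching laws}, arXiv:2207.08994.

\bibitem[MW]{MW} C. M\oe glin and J.-L. Waldspurger, \emph{La conjecture locale de Gross--Prasad pour les groupes sp\'eciaux orthogonaux: le cas g\'en\'eral}, Ast\'erisque 347 (2012).

\bibitem[Pr1]{Pr1} D. Prasad, \emph{Ext-analogues of branching laws}, Proc. ICM 2018, Vol. II.

\bibitem[Pr2]{Pr2} D. Prasad, \emph{Homological aspects of branching laws}, arXiv:2302.03492.

\bibitem[SV]{SV} B. Speh and D. Vogan, \emph{Reducibility of generalized principal series representations}, Acta Math. 145 (1980).

\bibitem[SZ]{SZ} B. Sun and C.-B. Zhu, \emph{Multiplicity one theorems: the Archimedean case}, Ann. of Math. 175 (2012).

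\bibitem[WZ]{WZ} K. Wu and H. Zhang, \emph{Archimedean Bernstein--Zelevinsky theory and homological branching laws}, arXiv:2509.08719.

\bibitem[XY]{XY} J. Xiao and J. Yu, \emph{A proof of Casselman's comparison conjecture}, arXiv:2611.25367.

\bibitem[Xue]{Xue} H. Xue, \emph{Bessel models for unitary groups and Schwartz homology}, preprint.

\end{thebibliography}

\end{document}
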